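# Volumes and Lyapunov exponents of orbit closures with relative periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the volume of every $GL_2^+(\mathbb R)$-orbit closure of translation surfaces, and of every stratum of finite-area $k$-differentials, as an intersection number. We do the same for sums of Lyapunov exponents of orbit closures. Relative periods enter through the determinant of a height pairing. It follows that the Masur–Veech volume of every arithmetic orbit closure is a rational multiple of a power of $\pi$, and that the Chen–Möller–Sauvaget conjectures hold for all strata of quadratic differentials. We also settle the conjecture of Eskin, Kontsevich and Zorich that $\pi^2c_{\rm area}$ is rational. This number always lies in the field of definition, so the conjecture holds for arithmetic orbit closures. It is false in general: we give an orbit closure in genus four whose sum of Lyapunov exponents is $2+\sqrt5/30$.

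## 1. Introduction

### 1.1. Setting

Consider a stratum of triples $(C,Z,\omega)$, where $\omega\neq0$ is a holomorphic 1-form on $C$ and $Z$ is a nonempty finite set containing its zeros. A *linear submanifold* is a connected smooth algebraic orbifold $M$ with a quasi-finite $\mathbb C^*$-equivariant map to the stratum, which period coordinates identify locally with an open subset of a linear subspace $V\subset H^1(C,Z;\mathbb C)$. Let $H$ be the image of $V$ in $H^1(C;\mathbb C)$, and write
$$0\to R\to V\to H\to0,\qquad a=\dim H,\quad r=\dim R,\quad d=a+r .$$

We call $M$ *polarized* if $H=H^{1,0}\oplus H^{0,1}$. The area form $h(v,w)=\frac{\mathrm i}2\int v\wedge\bar w$ then has signature $(a-q,q)$ on $H$, where $q=\dim H^{0,1}$. Orbit closures, after normalization, are polarized linear submanifolds [EM, EMM, Fi1, Fi2]. So are the components of strata of primitive finite-area $k$-differentials, through their canonical covers.

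Let $K\subset\mathbb C$ be a conjugation-invariant field over which $V$ is defined. For an orbit closure we take its field of definition, a real number field [Wr]. The orbit closure is *arithmetic* if $K=\mathbb Q$.

Choose degree zero divisors $D_1,\dots,D_r$ supported on $Z$, with coefficients in $K$, that restrict to a basis of $R^*$. This basis and an $h$-orthonormal basis of $H$ determine a Lebesgue measure $d\mathrm{vol}$ on $V$. It is monodromy invariant, because the monodromy on $R$ is finite. Put
$$\operatorname{Vol}(M)=\mathrm{vol}\{h(\omega,\omega)\le1\}.$$
All volumes and integrals are taken in the orbifold sense.

A *model* of $M$ is a connected smooth proper Deligne–Mumford stack $\bar X$ with a normal crossing divisor $\bar X\setminus X$ and a generically finite dominant map $X\to\mathbb PM=M/\mathbb C^*$. We require that $(C,Z)$ extend over $\bar X$ as a stable curve with labelled points, and that $L=\mathbb C\omega$ extend as a line subbundle of the Hodge bundle. Models exist, and each is dominated by one that is a smooth projective variety. We write
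$$\xi=-c_1(L),\qquad\langle\alpha\rangle=\frac1{\deg(X/\mathbb PM)}\int_{\bar X}\alpha .$$

### 1.2. What was known

For strata of abelian differentials, Eskin and Okounkov proved that Masur–Veech volumes lie in $\mathbb Q\pi^{2g}$ [EO1]. Intersection formulas are due to Sauvaget [Sa] and to Chen, Möller, Sauvaget and Zagier [CMSZ]. Lyapunov sums for spaces of torus covers were treated in [CMZ]. Volumes of strata of quadratic differentials lie in $\mathbb Q[\pi^2]$ [EO2], and are known explicitly in genus zero [AEZ]. The growth constants for triangulations and quadrangulations are polynomials in $\pi$ [En].

For general $M$, the known results require $r=0$. In that case Koziarz and Nguyen proved $\operatorname{Vol}(M)\in\mathbb Q\pi^d$ [KN]; see also [CoMZ, Ng2]. Chen, Goujard and Möller proved intersection formulas for $c_{\rm area}$ and the Lyapunov sum, again for $r=0$ [CGM].

Three problems remained for $r>0$:

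1. Relate the volume of a linear submanifold to intersection numbers [CM, Problem 3.11].
2. Prove the formulas of Chen, Möller and Sauvaget for quadratic differentials with zeros of even order [CMS, Conjectures 1.1 and 1.9]. The volume formula is still recorded as conjectural in [MP].
3. Decide whether $\pi^2c_{\rm area}$ is rational for every orbit closure [EKZ, Conjecture 3].

### 1.3. Results

In §2 we define, on every model, a Hermitian $r\times r$ matrix $B$ with entries in $H^2(\bar X;K)$. It is the $H$-component of the height pairing of the divisors $D_j$.

**Theorem A.** *For every polarized linear submanifold,*
$$\operatorname{Vol}(M)=\frac{(-1)^q\pi^a}{d!}\,\langle\xi^{a-1}\det B\rangle\ \in\ K\pi^a .$$

**Theorem B.** *Let $M$ be an orbit closure and $E\subset H^1(C;\mathbb R)$ a subvariation of Hodge structure, for example all of $H^1$. Put $\lambda_E=c_1(E^{1,0})$. The sum of the nonnegative Lyapunov exponents of $E$ is*
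$$\Lambda(E)=-\frac{\langle\lambda_E\,\xi^{a-2}\det B\rangle}{\langle\xi^{a-1}\det B\rangle}\ \in\ K .$$

**Corollary C.**

1. *For every orbit closure, $\pi^2c_{\rm area}\in K$.*
2. *For every arithmetic orbit closure, the Masur–Veech volume lies in $\mathbb Q\pi^a$, and $\pi^2c_{\rm area}$ and the sum of Lyapunov exponents are rational.*
3. *Fix a genus $g$ and the valencies of $n\geq1$ singular vertices. Suppose that $n'$ of these valencies are not divisible by $6$. If $n'>0$, the number of such triangulations with at most $m$ faces is $(c+o(1))m^{2g+n-2}$, with $c\in\mathbb Q(\sqrt3\pi)^{2g+n'-2}$. If $n'=0$, it is $(c+o(1))m^{2g+n-1}$, with $c\in\mathbb Q\pi^{2g}$. The same holds for quadrangulations, with $4$ in place of $6$ and $\pi$ in place of $\sqrt3\pi$.*

The main theorems of [KN] are the case $r=0$ of the volume statement in (2) and the case $n'=n$ of (3).

For strata, $\det B$ can be replaced by a product of $\psi$-classes. Let $\mathcal Q$ be a component of a stratum of primitive $k$-differentials in genus $g$, with $k\ge2$ and labelled singularities of orders $m_1,\dots,m_n>-k$. Let $m_1,\dots,m_r$ be the orders divisible by $k$. Then $d=2g-2+n$ and $a=d-r$. Let $\zeta=c_1(\mathcal O(1))$ on the incidence variety compactification $\mathbb P\overline{\mathcal Q}$, and put
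$$I(\alpha)=\int_{\mathbb P\overline{\mathcal Q}}\alpha\,\psi_1\cdots\psi_r .$$

**Theorem D.** *With the divisors $D_j$ of §6,*
$$\operatorname{Vol}(\mathcal Q)=\frac{(-1)^q\pi^ak^{r-a}}{d!}\,I(\zeta^{a-1}).$$
*For $k=2$, Conjectures 1.1 and 1.9 of [CMS] hold, component by component. That is, with $s=n-r$,*
$$\mathrm{vol}_{MV}(\mathcal Q)=\frac{2^{r-s+3}(2\pi\mathrm i)^{2g-2+s}}{(2g-3+r+s)!}\,I(\zeta^{a-1}),$$
$$L^+=-2\,\frac{I(\lambda_1\zeta^{a-2})}{I(\zeta^{a-1})},\qquad c_{\rm area}=-\frac1{2\pi^2}\frac{I(\delta\,\zeta^{a-2})}{I(\zeta^{a-1})}.$$

Here $L^+$ is the Lyapunov sum of the invariant part of the cohomology of the double cover. The classes $\lambda_1$ and $\delta$ are the Hodge and boundary classes of $\overline{\mathcal M}_{g,n}$.

**Theorem E.** *There are two three-dimensional orbit closures $M_\pm\subset\mathcal H(2,2,1,1)$ with*
$$\pi^2c_{\rm area}=\frac{47}{12}\pm\frac{\sqrt5}{10},\qquad\Lambda(H^1)=2\pm\frac{\sqrt5}{30}.$$

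Theorem E disproves [EKZ, Conjecture 3]. It also disproves the formula proposed for arbitrary orbit closures in [CMS, Conjecture 4.3], which would give rational values. Theorem B is a corrected form of that formula.

### 1.4. Method

The matrix $B$ is represented by a matrix $\beta$ of Betti forms. We show that the volume form differs from a multiple of $\xi^{a-1}\det\beta$ by an exact form. This is a version, with coefficients, of Hirzebruch's proportionality principle in the form given by Kobayashi and Ono [KO]. The primitive is bounded for a Kähler metric of finite volume, so a cut-off argument in the style of Gaffney applies.

Integrals of products of Betti forms need not equal the corresponding intersection numbers [BKK]. In §5 we show that they do for the products we need. Sections 6 and 7 prove Theorems D and E. Section 7 is independent of the rest of the paper.

## 2. The height matrix

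Fix a model. We use $d^c=\mathrm i(\bar\partial-\partial)$. Let $y\ge2$ be minus the logarithm of the squared norm, for a smooth metric, of a section defining the boundary.

The orthogonal projector onto a subvariation of $H^1$ is flat and preserves the Hodge decomposition. It therefore extends to Deligne's canonical extension. Thus $H^{1,0}$, $\overline{H^{0,1}}$ and $E^{1,0}$ extend as summands of the Hodge bundle on $\bar X$.

### 2.1. Betti forms

Let $D$ be a degree zero divisor supported on $Z$. Locally on $X$, choose a flat chain $\gamma$ with $\partial\gamma=D$. For $v\in H^1(C;\mathbb C)$, let $u_D(v)$ be the integral over $\gamma$ of the harmonic representative of $v$.

Changing $\gamma$ adds a flat section to $u_D$. Hence $du_D$ is a global closed 1-form with values in $H^1(C)^*$. Also, $s_D=\gamma-u_D$ is a global smooth section of $H_1(C,Z;\mathbb C)$. It has boundary $D$ and vanishes on harmonic forms. Differentiating $s_D(\eta)=0$ for a family $\eta$ of harmonic forms gives
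$$du_D(\eta)=s_D(\nabla\eta).\tag{1}$$
Holomorphic families of holomorphic forms have holomorphic relative periods. So $du_D(\eta)$ has type $(1,0)$ when $\eta$ is holomorphic, and type $(0,1)$ when $\eta$ is antiholomorphic.

Let $e_l$ be an orthogonal basis of $H$ with $h(e_l,e_l)=\epsilon_l=\pm1$. Define a flat pairing on $H^1(C)^*$ by
$$(u,u')=\frac{\mathrm i}2\sum_l\epsilon_l\,u(e_l)\,\overline{u'(e_l)} .$$
It is defined over $K$, because $h$ is $\frac{\mathrm i}2$ times the intersection form. Set
$$\beta(D,D')=(du_D,du_{D'}),\qquad\beta=\big(\beta(D_i,D_j)\big)_{i,j}.$$
These are closed $(1,1)$-forms. In a basis adapted to the Hodge decomposition, every term of $\beta(D,D)$ is semipositive, by the statement on types.

Let $\beta^{\rm all}$ be the same construction with $H^1(C)$ in place of $H$. Let $\beta^+$ be the sum of the forms $\beta^{\rm all}(D,D)$ over a basis of the integral degree zero divisors. For each $D$, a constant multiple of $\beta^+$ dominates $\beta(D,D)$ and the squared Hodge norm of $du_D$.

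### 2.2. Near the boundary

In this subsection $H$ and the $D_j$ are real. The discussion therefore covers $\beta^{\rm all}$.

Take a small polydisc in which the boundary is $t_1\cdots t_m=0$. A node $e$ of the central fibre has a vanishing cycle $w_e$, and its smoothing parameter is a unit times $\prod_it_i^{n_{ie}}$. Choose real symplectic coordinates $(v',v'')$ on $H$ such that $v(w_e)=c_e^Tv'$ for constant vectors $c_e$.

Write $H^{1,0}=\{v''=\Pi v'\}$, and write $\int_{\gamma_j}v=z_j^Tv'$ for $v\in H^{1,0}$. Let $z$ be the matrix with columns $z_j$. The Picard–Lefschetz formula and the standard asymptotics of periods give
$$\Pi=\sum_i\frac{\log t_i}{2\pi\mathrm i}P_i+\text{holomorphic},\qquad z=\sum_i\frac{\log t_i}{2\pi\mathrm i}Q_i+\text{holomorphic}.\tag{2}$$
Here $P_i=\sum_en_{ie}c_ec_e^T$, and the columns of $Q_i$ lie in the image of $P_i$. Moreover, for some $c>0$,
$$Y:=\operatorname{Im}\Pi\ \ge\ c\Big(1+\sum_i\big|\log|t_i|\big|\,P_i\Big).$$

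The coordinates of $u=(u_{D_j}|_H)_j$ are
$$u''=Y^{-1}\operatorname{Im}z,\qquad u'=\operatorname{Re}z-(\operatorname{Re}\Pi)u''.$$
One has $\beta_{ij}=du_i'^T\wedge du_j''+du_j'^T\wedge du_i''$, and differentiation gives the familiar formula
$$\beta=dd^cG,\qquad G=(\operatorname{Im}z)^TY^{-1}\operatorname{Im}z.\tag{3}$$

We record two consequences.

**(a)** $G=O(y)$. The Hodge metric on the Hodge bundle is bounded below by a smooth metric, and above by $y$ times a smooth metric.

**(b)** Suppose $m=1$. Adding absolute cycles to the $\gamma_j$, we can arrange $Q_1=0$. When $H=H^1(C)$ and the divisors are rational, the new chains can be taken rational, and they are monodromy invariant. Now $G$ is bounded. On the circles $t_1=\varepsilon e^{\mathrm i\vartheta}$, $0\le\vartheta\le2\pi$, the section $u$ is uniformly bounded. Also $\partial u/\partial\vartheta\to0$ as $\varepsilon\to0$, because $P_1Y^{-1}\to0$.

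### 2.3. The class $B$

We return to general $H$. A plurisubharmonic function on the punctured polydisc that is $O(y)$ becomes bounded above after adding a multiple of $\sum\log|t_i|$. It then extends across the boundary. So $\beta^+$ has finite mass by (a), and hence so does $\beta(D,D)$.

By the Skoda–El Mir theorem and polarization, the extension by zero of $\beta_{ij}$ is a closed current on $\bar X$. We define $B_{ij}$ to be its cohomology class.

**Lemma 2.1.** $B_{ij}\in H^2(\bar X;K)$.

*Proof.* Push-forward along a generically finite map of models multiplies the current by the degree. So we may assume that $\bar X$ is a smooth projective variety.

Represent a class in $H_2(\bar X;\mathbb Z)$ by a map from a closed oriented surface $\Sigma$. We may assume that $\Sigma$ meets the boundary only at finitely many smooth points, and that near each of them it is, up to orientation, a transverse holomorphic disc.

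By (b), $\beta^+$ has bounded potentials near these points. The same then holds for any closed positive current that it dominates. A bounded subharmonic function has no atom, so the period of $B_{ij}$ on $\Sigma$ is
$$\int_\Sigma\beta_{ij}=\int_\Sigma(ds_i,ds_j),\qquad s_j:=s_{D_j}.$$

The section $s_j$ lies in the flat affine bundle of chains with boundary $D_j$. Choose another section $s_j'$ of this bundle that is piecewise affine on a triangulation of $\Sigma$, has $K$-rational values at the vertices, and near each puncture equals the invariant chain given by (b). Then $\int_\Sigma(ds_i',ds_j')\in K$, triangle by triangle.

The difference of the two integrands is the differential of
$$(s_i-s_i',ds_j)-(ds_i',s_j-s_j').$$
Near a puncture this form equals $(u_{D_i},du_{D_j})$. By (b), its integral over a small circle tends to zero. So the two integrals agree. ∎

## 3. A Stokes lemma

Let $\xi_h$, $\lambda_h$ and $\lambda_{E,h}$ be the Chern forms of $L^*$, the Hodge bundle and $E^{1,0}$, for the Hodge metrics.

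For a local holomorphic section $\omega$ of $L$, let $\mu'$ and $\mu''$ be the components of $\nabla\omega/\|\omega\|$ in $H^{1,0}\cap\omega^\perp$ and in $H^{0,1}$. Write $|\mu|^2=\mathrm i\sum\mu_l\wedge\bar\mu_l$ in a frame that is orthonormal for the Hodge metric. The standard curvature formulas give
$$2\pi\xi_h=|\mu'|^2-|\mu''|^2,\qquad2\pi\lambda_h\ge|\mu''|^2,\qquad0\le\lambda_{E,h}\le\lambda_h.$$

Fix a smooth positive $(1,1)$-form $\varpi$ on $\bar X$. Call a form on $X$ *tame* if it is bounded for the metric
$$\kappa_0=\varpi+(\xi_h+3\lambda_h)+\beta^+ .$$
Smooth forms on $\bar X$ are tame, and so are $\xi_h$, $\lambda_{E,h}$ and $\beta_{ij}$. The components of $\mu'$, $\mu''$ and $du_D$ in orthonormal frames are also tame.

**Lemma 3.1.** *Tame forms of top degree are integrable. Moreover:*

1. *If $\eta$ and $d\eta$ are tame and $d\eta$ has top degree, then $\int_Xd\eta=0$.*
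2. *Let $f=O(\log y)$ be a smooth function on $X$ with $dd^cf$ tame. Let $T$ be a closed tame form of type $(d-2,d-2)$. Then $\int_Xdd^cf\wedge T=0$.*

*Proof.* After pulling back, we may assume that $\bar X$ is projective and that $\varpi$ is Kähler. The form $dd^cy$ extends smoothly to $\bar X$. So for a large constant $c$,
$$\kappa:=\kappa_0+c\,\varpi-dd^c\sqrt y\ \ge\ \kappa_0+\tfrac14y^{-3/2}\,dy\wedge d^cy .$$

By (a), the Kähler form $\kappa$ has local potentials that are $O(y)$. It therefore extends to a closed positive current on $\bar X$. Non-pluripolar products of closed positive $(1,1)$-currents on a compact Kähler manifold have finite mass [BEGZ, Proposition 1.6]. Hence $(X,\kappa)$ has finite volume, which proves integrability.

Let $\chi$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The functions $\chi_N=\chi(y/N)$ have compact support in $X$, and
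$$|d\chi_N|_\kappa=O(N^{-1/4}),\qquad|dd^c\chi_N|_\kappa=O(N^{-1/2}).$$
Thus $\int\chi_N\,d\eta=-\int d\chi_N\wedge\eta$ tends to zero. Likewise
$$\int\chi_N\,dd^cf\wedge T=\int f\,dd^c\chi_N\wedge T=O(N^{-1/2}\log N).$$
Dominated convergence finishes the proof. ∎

## 4. Proportionality

Let $\mathbb D=\{[v]\in\mathbb P(H):h(v,v)>0\}$. The form $\xi_h$ is the pull-back of the invariant form $\frac{\mathrm i}{2\pi}\partial\bar\partial\log h(v,v)$ on $\mathbb D$, which we also denote by $\xi_h$.

Let $\mathsf G=U(H,h)$, and let $\mathcal F$ be the space of constant complex $2r$-forms on the real vector space $(H^*)^r$. When $H$ and the $D_j$ are real, we may instead take $\mathsf G=Sp(H_{\mathbb R})$ and constant forms on $(H_{\mathbb R}^*)^r$.

Locally, $([\omega],u)$ maps $X$ to $\mathbb D\times(H^*)^r$. This map is well defined up to $\mathsf G$ and translations of $u$. So $\mathsf G$-invariant $\mathcal F$-valued forms on $\mathbb D$ pull back to global forms on $X$, compatibly with $d$.

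*All these pull-backs are tame.* To see this at a point of $X$, choose an orthonormal frame of $H$ adapted to the Hodge decomposition, with $e_1=\omega/\|\omega\|$. In the symplectic case choose it stable under conjugation. The group $\mathsf G$ is transitive on such frames. The pull-back is therefore a fixed polynomial in the components of $\mu'$, $\mu''$, $du$ and their conjugates.

The form $\det\beta$ comes from an element of $\mathcal F^{\mathsf G}$. We compare it with the invariant $\mathcal F$-valued function
$$\Theta([v])=\prod_{j=1}^r\frac{\frac{\mathrm i}2\,du_j(v)\wedge\overline{du_j(v)}}{h(v,v)} .$$

**Lemma 4.1.** *Let $\nu$ be a closed invariant scalar $2j$-form on $\mathbb D$ such that $\nu\wedge\Theta$ is closed. Then there is a constant $c$ such that*
$$\nu\wedge\Theta-c\,\frac{(a-1)!}{(d-1)!}\,\xi_h^j\wedge\det\beta$$
*is the differential of an invariant $\mathcal F$-valued form. If $\nu=\xi_h^j$, one can take $c=1$.*

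*Proof.* The stabilizer of $[e_1]$ is $U(1)\times U(a-q-1,q)$ or $U(1)\times Sp(a-2,\mathbb R)$, so it is connected. The complex of invariant $\mathcal F$-valued forms is thus a relative Lie algebra complex, which depends only on the complexified pair of Lie algebras.

It is therefore isomorphic to the corresponding complex for the compact form $\mathsf G_c$ of $\mathsf G$. This group is $U(a)$ or the compact symplectic subgroup of $U(a)$. In both cases it is transitive on the unit sphere of $\mathbb C^a$, and the compact dual of $\mathbb D$ is $\mathbb P^{a-1}$. The form $\xi_h$ corresponds to the Fubini–Study form.

Averaging over the connected group $\mathsf G_c$ shows that the cohomology of the complex is $H^*(\mathbb P^{a-1})\otimes\mathcal F^{\mathsf G}$. Hence $\nu$ is cohomologous to $c\,\xi_h^j$ for some $c$. Also $\nu\wedge\Theta$ is cohomologous to $\nu\wedge\Theta_0$, where $\Theta_0\in\mathcal F^{\mathsf G}$ is the $\mathsf G_c$-average of $\Theta([e_1])$.

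To compute $\Theta_0$, identify the conjugate space of $H$ with $H^*$ by $h$. The orbit of $(e_1,\bar e_1)$ under $\mathsf G_c$ then consists of the pairs
$$\Big(\sum_lx_le_l,\ \sum_l\epsilon_l\bar x_l\bar e_l\Big),\qquad\sum_l|x_l|^2=1.$$
The mean of $x_{l_1}\cdots x_{l_r}\bar x_{l'_1}\cdots\bar x_{l'_r}$ over the sphere is
$$\frac1{a(a+1)\cdots(a+r-1)}\sum_{\sigma\in S_r}\prod_j\delta_{l_j,\,l'_{\sigma(j)}}.$$
Reordering the conjugated 1-forms contributes the sign of $\sigma$. Hence $\Theta_0=\frac{(a-1)!}{(d-1)!}\det\beta$. ∎

**Proposition 4.2.** *The formulas of Theorems A and B hold when $\xi,\lambda_E,B$ are replaced by the forms $\xi_h,\lambda_{E,h},\beta$ and the integrals are taken over $X$.*

*Proof.* **The volume.** The functionals $s_{D_j}$ restrict to $D_j$ on $R$. By (1), on $M$ we have
$$d\mathrm{vol}=d\mathrm{vol}_H\wedge\prod_j\tfrac{\mathrm i}2\,s_{D_j}(d\omega)\wedge\overline{s_{D_j}(d\omega)}=h(\omega,\omega)^r\,d\mathrm{vol}_H\wedge\Theta .$$
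Integrating $d\mathrm{vol}_H$ along the discs $\{h\le1\}$ gives $(-1)^q\frac{\pi^a}{a!}\xi_h^{a-1}$, as one checks at $[e_1]$; compare [KN, §3]. The factor $h^r$ multiplies the radial integral by $a/d$. So the measure induced on $\mathbb PM$ is
$$\frac{(-1)^q\pi^a}{d\,(a-1)!}\ \xi_h^{a-1}\wedge\Theta.\tag{4}$$
As an $\mathcal F$-valued form on $\mathbb D$ this has top degree, so it is closed. Lemmas 4.1 and 3.1(1) give the volume formula.

**Lyapunov exponents.** Take $\mathsf G=Sp(H_{\mathbb R})$. The map $[v]\mapsto\operatorname{span}(\operatorname{Re}v,\operatorname{Im}v)$ fibres $\mathbb D$ over the space of symplectic planes. That space has real dimension $2a-4$ and carries an invariant volume form. Let $\nu$ be the pull-back of this form.

The $j$-th factor of $\Theta$ equals $du_j(\operatorname{Re}v)\wedge du_j(\operatorname{Im}v)/h(v,v)$, which depends only on the plane. Hence $\nu\wedge\Theta$ is closed.

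The tangent line to the Teichmüller disc through $[\omega]$ is spanned by $\bar\omega\in V/\mathbb C\omega$. It lies in the kernel of $\nu$. By (1) it also lies in the kernel of $\Theta$, since $s_D(\bar\omega)=0$. So for every 2-form $\alpha$,
$$\alpha\wedge\nu\wedge\Theta=\frac{\alpha|_{\rm disc}}{\xi_h|_{\rm disc}}\ \xi_h\wedge\nu\wedge\Theta .$$
By invariance, $\xi_h\wedge\nu$ is a nonzero constant multiple of $\xi_h^{a-1}$. Thus $\xi_h\wedge\nu\wedge\Theta$ is a nonzero multiple of the affine measure (4).

The Kontsevich–Forni formula [Ko, Fo, FMZ] states that $\Lambda(E)$ is the mean of $-\lambda_{E,h}|_{\rm disc}/\xi_h|_{\rm disc}$ for this measure. Therefore
$$\Lambda(E)=-\frac{\int_X\lambda_{E,h}\wedge\nu\wedge\Theta}{\int_X\xi_h\wedge\nu\wedge\Theta}.$$
By Lemmas 4.1 and 3.1(1), we may replace $\nu\wedge\Theta$ in both integrals by the same multiple of $\xi_h^{a-2}\wedge\det\beta$. This multiple is nonzero because the denominator is nonzero. ∎

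## 5. From forms to intersection numbers

At a point $o\in\bar X$, let $N_i$ be the logarithms of the monodromies around the boundary branches through $o$. Put $W_o=\sum_iN_i(H)$. By the Picard–Lefschetz formula, $h(N_iv,v)$ is a nonzero constant times $\sum_en_{ie}|v(w_e)|^2$. It follows that $\dim W_o$ is the dimension of the span of the functionals $w_e|_H$. The sets
$$S_j=\{o:\dim W_o\ge j\}$$
are closed unions of boundary strata.

**Lemma 5.1.** *Let $T$ be a connected smooth projective variety mapping onto the closure of a boundary stratum. Over a dense open subset of $T$, the quotient $H/W$ is a local system containing $L$. If $L$ lies in a local subsystem $U\subset H/W$ of rank $\ell$, then $\xi^\ell|_T=0$.*

*Proof.* We may blow up $T$ so that the complement of the open subset has normal crossings.

In the standard local frames of the canonical extension of $H$, the residues are constant multiples of the $N_i$. The images of the residues along the branches containing $T$ therefore span a subbundle $W$ over all of $T$. The quotient inherits a flat logarithmic connection on $T$ with nilpotent residues.

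A nonzero stable differential has nonzero class in $H^1(C\setminus\text{nodes})$, whereas $W$ restricts to zero there. So $L$ is a line subbundle of the quotient at every point of $T$. By continuity it is a line subbundle of the canonical extension $\bar U$ of $U$.

A bundle with a flat logarithmic connection with nilpotent residues has vanishing rational Chern classes [EV, Appendix B]. The bundle $\bar U\otimes L^*$ has a nowhere vanishing section. Hence $0=c_\ell(\bar U\otimes L^*)=\xi^\ell$. ∎

**Corollary 5.2.** *For $1\le j\le a$, the class $\xi^{a-j}$ is represented by a smooth closed form $\sigma_j$ with compact support in $\bar X\setminus S_j$.*

*Proof.* Apply the lemma with $U=H/W$. It shows that $\xi^{a-j}$ vanishes on a smooth projective variety surjecting onto $S_j$. A class from the smooth proper space $\bar X$ with this property vanishes on $S_j$ itself [De, Proposition 8.2.7]. It then vanishes on a neighbourhood that retracts onto $S_j$. ∎

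For Theorem B we must also control the singularities of $\beta$ along $S_1\setminus S_2$. The next lemma depends on the fact that we take a determinant.

**Lemma 5.3.** *Suppose that $H$ and the $D_j$ are real. For every smooth closed form $\sigma$ with compact support in $\bar X\setminus S_2$,*
$$\int_X\sigma\wedge\det\beta=\int_{\bar X}[\sigma]\det B.$$

*Proof.* **Step 1: local potentials.** Work in a small closed polydisc centred outside $S_2$. We may assume that all the $c_e$ are multiples of the first basis vector $\mathbf e$. In (2) we then have
$$P_i=p_i\,\mathbf e\mathbf e^T,\qquad Q_i=p_i\,\mathbf e\,x_i^T,\qquad p_i\ge0,\quad x_i\in\mathbb R^r.$$
Let $J=\{i:p_i>0\}$, and put $y_i=-\frac{p_i}{2\pi}\log|t_i|$. Taking a Schur complement in (3) gives
$$G=G_0+\frac{b\otimes b}\rho,\qquad\rho=\rho_0+\sum_{i\in J}y_i,\qquad b=b_0+\sum_{i\in J}y_ix_i .$$
Here $G_0,\rho_0,b_0$ are real analytic on the polydisc, and $\rho$ is bounded away from zero.

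Put $x=b/\rho$, which is bounded, and $g=G-\sum_{i\in J}y_i\,x_i\otimes x_i$. Then $dd^cg=\beta$ on $X$, and
$$d^cg=d^cG_0+x\otimes d^cb_0+d^cb_0\otimes x-x\otimes x\,d^c\rho_0-\sum_{i\in J}(x-x_i)\otimes(x-x_i)\,d^cy_i.\tag{5}$$
The form $d^cy_i$ is a constant multiple of $d\vartheta_i$, where $\vartheta_i=\arg t_i$.

The function $g$ is bounded near smooth points of the boundary. So the difference of two such local potentials extends as a pluriharmonic function. A partition of unity now gives
$$\beta=B_0+dd^cg,$$
where $B_0$ is a matrix of smooth closed forms on $\bar X\setminus S_2$. The new global function $g$ still satisfies (5) locally, with a different smooth $G_0$.

**Step 2: no boundary terms.** Regard $r\times r$ matrices as elements of $\mathbb R^r\otimes\mathbb R^r$, and multiply them in the commutative algebra $\bigoplus_l\Lambda^l\mathbb R^r\otimes\Lambda^l\mathbb R^r$. In this algebra $\beta^r=r!\det\beta$. Consider a form of degree $2d-3$ of the shape
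$$\eta=\alpha\wedge d^cg\wedge(dd^cg)^l\wedge B_0^{\,l'},$$
where $\alpha$ is smooth with compact support in $\bar X\setminus S_2$. We claim that $\int_Xd\eta=0$.

We may assume that $\alpha$ is supported in the interior of one polydisc. By (5), $\eta$ is the pull-back of a smooth form $\tilde\eta$ under the map
$$t\longmapsto\big(t,(\vartheta_i)_{i\in J},x(t)\big)\in\text{polydisc}\times(S^1)^J\times\mathbb R^r,$$
defined where $\prod_{i\in J}t_i\neq0$. The image is bounded and definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. Its closure has a $C^1$ triangulation compatible with any finite family of definable subsets [OS, CP]. Stokes' theorem therefore expresses $\int d\eta$ as the integral of $\tilde\eta$ over a chain in the frontier of the image.

For $\emptyset\ne I\subset J$, let $F_I$ be the manifold defined by the following conditions:

- $t_i=0$ for $i\in I$;
- $t_i\ne0$ and $\vartheta_i=\arg t_i$ for $i\in J\setminus I$;
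- $x$ lies in the affine span of $\{x_i:i\in I\}$.

The formula for $x$ shows that the frontier lies in $\bigcup_IF_I$. Let $U_I$ be the direction space of this affine span. Then $\dim U_I\le|I|-1$, so
$$\dim F_I=2(d-1)-|I|+\dim U_I\le2d-3.$$

A nonzero $(2d-3)$-form on $F_I$ thus has top degree, and must contain every $d\vartheta_i$ with $i\in I$. On $F_I$, both $x-x_i$ and $dx$ take values in $U_I$. By (5), each of these $d\vartheta_i$ comes from a different factor of $\tilde\eta$, and with a coefficient in $U_I\otimes U_I$. Since $\Lambda^{|I|}U_I=0$, the form $\tilde\eta$ vanishes on $F_I$. This proves the claim.

**Step 3: conclusion.** The claim with $l=l'=0$ shows that $B_0$ represents $B$ on $\bar X\setminus S_2$. Expanding $\beta^r=(B_0+dd^cg)^r$, the claim also gives $\int\sigma\wedge\det\beta=\int\sigma\wedge\det B_0$. ∎

**Proof of Theorems A and B.** Start from Proposition 4.2. By (a), the forms $\xi_h$ and $\lambda_{E,h}$ differ from smooth Chern forms by $dd^c$ of functions that are $O(\log y)$. By Lemma 3.1(2), we may replace them by these smooth forms, one factor at a time. By Lemma 3.1(1), we may then replace the smooth representative of $\xi^{a-j}$ by $\sigma_j$. We use $j=1$ for $\xi^{a-1}\det\beta$ and $j=2$ for $\lambda_E\xi^{a-2}\det\beta$.

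Outside $S_1$, every class in $H$ vanishes on all the vanishing cycles. The forms in $H^{1,0}$ and $\overline{H^{0,1}}$ therefore have no residues, and their absolute and relative periods extend holomorphically. So the Hodge decomposition of $H$ and the sections $u_D|_H$ extend smoothly. Thus $\beta$ is a smooth representative of $B$ on $\bar X\setminus S_1$, which settles the case $j=1$.

Lemma 5.3 settles the case $j=2$. The resulting numbers lie in $K$ by Lemma 2.1. ∎

**Proof of Corollary C.** For an orbit closure in $\mathcal H(m_1,\dots,m_n)$, [EKZ, Theorem 1] and the regularity theorem of [AMY] give
$$\Lambda(H^1)=\frac1{12}\sum_i\frac{m_i(m_i+2)}{m_i+1}+\frac{\pi^2}3c_{\rm area}.\tag{6}$$
With Theorem B, this proves (1).

Now suppose that $V$ is defined over $\mathbb Q(\mathrm i)$ or $\mathbb Q(\sqrt{-3})$. Take a basis of $V$ over this field that extends the basis of $R$ dual to the $D_j$. In these coordinates, $d\mathrm{vol}$ is $|\det h|$ times Lebesgue measure, where the determinant is taken on $H$.

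Over $\mathbb Q(\mathrm i)$, the number $\det h$ is rational. So the lattice of classes with periods in $\mathbb Z[\mathrm i]$ has rational covolume for $d\mathrm{vol}$. This proves (2).

Over $\mathbb Q(\sqrt{-3})$, the matrix of $\sqrt3\,h$ is Hermitian with entries in that field. So $\det h\in\mathbb Q\,(\sqrt3)^{a}$, and the lattice of classes with periods in $\mathbb Z[e^{\pi\mathrm i/3}]$ has covolume in $\mathbb Q\,(\sqrt3)^{a+d}$.

By [Ng1] and [KN, §6], the leading coefficient of the number of tilings is a rational combination of the lattice-normalized volumes of the relevant strata of $k$-differentials of maximal dimension $d$. For triangles there is an additional factor $(\sqrt3/4)^d$. This reduction needs no condition on the valencies. We have $(d,a)=(2g+n-2,\,2g+n'-2)$ if $n'>0$, and $(d,a)=(2g+n-1,\,2g)$ if $n'=0$. Theorem A gives (3). ∎

## 6. Strata of $k$-differentials

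Now $C$ is the canonical cover, with deck transformation $\tau$, and $\tau^*\omega=\theta\omega$ for a primitive $k$-th root of unity $\theta$. The spaces $V$ and $H$ are the full $\theta$-eigenspaces of $\tau^*$.

Call a chain or a divisor a *$\theta$-chain* or a *$\theta$-divisor* if $\tau_*$ multiplies it by $\theta$. Then $R^*$ is the space of $\theta$-divisors on $Z$. It has the basis
$$D_j=\sum_{l=0}^{k-1}\theta^{-l}\tau^l\hat x_j\qquad(1\le j\le r),$$
where $\hat x_j$ lies over the $j$-th singularity. Put
$$\Psi(D,D')=\sum_{x\in Z}D(x)\overline{D'(x)}\,\psi_x.$$
In our basis, $\det\Psi=k^r\psi_1\cdots\psi_r$.

As a model we use the space of multi-scale $k$-differentials with $Z$ labelled [BCGGM, CoMZ, CoMS]. Its boundary divisors are of two kinds.

- Over a *horizontal* divisor, the generic curve has one $\tau$-orbit of nodes, and $\omega$ has nonzero residues at them.
- Over a *vertical* divisor, the generic curve has two levels, and every node joins the two levels. The form $\omega$ is holomorphic on the upper level and zero on the lower level. Each lower component $v$ carries a rescaled limit $\omega_v\ne0$ of $\omega$. Its poles are exactly the nodes of $v$, and its zeros lie in $Z$.

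### 6.1. The height formula

Let $\Delta$ be a boundary divisor. Give each edge $e$ of its dual graph the length $n_e$, the order of vanishing along $\Delta$ of the smoothing parameter of $e$. Equip 1-chains with the inner product $\sum_en_ef(e)\overline{f'(e)}$.

Let $f_D$ be the 1-chain that is orthogonal to all cycles and whose boundary is the multidegree of $D$. Let $\Phi_\Delta(D,D')$ be the inner product of $f_D$ and $f_{D'}$.

We use the known asymptotics of the Néron height pairing ([HdJ]; see also [Ha]). They say that the class of the current $\beta^{\rm all}$ is $\Psi-\sum_\Delta\Phi_\Delta[\Delta]$. Here $-\Psi$ is the class of the Deligne pairing, and $\Phi_\Delta$ is the Green's function of the graph.

For a $\theta$-divisor $D$, the form $du_D$ vanishes on the other eigenspaces of $H^1(C)$. So $\beta=\beta^{\rm all}$ on $\theta$-divisors, and
$$B=\Psi-\Phi,\qquad\Phi:=\sum_\Delta\Phi_\Delta[\Delta].\tag{7}$$

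If $\Delta$ is horizontal, then $\Phi_\Delta=0$. Indeed, the $\theta$-chains on its graph form a space of dimension at most one, and the complex conjugates of the residues of $\omega$ form a nonzero $\theta$-cycle. So the $\theta$-chain $f_D$ is a cycle, and hence zero.

**Lemma 6.1.** *Let $j=a-1$, or let $k=2$ and $j=a-2$. Let $\Delta$ be vertical. Let $T\to\Delta$ be a generically finite surjection from a connected smooth projective variety, over which the components and nodes of the generic curve are labelled. Suppose that $\xi^j|_T\ne0$.*

*Then there is a subspace $\mathcal D\subset R^*$ of dimension $\ell\ge1$ such that, for all $D\in\mathcal D$ and $D'\in R^*$:*

1. *$\Phi_\Delta(D,D')=0$;*
2. *the classes $\Psi(D,D')|_T$ and $\Phi(D,D')|_T$ are pulled back from a fixed space of dimension less than $\ell$.*

*Proof.* **Step 1: the lower level has no absolute periods.** Let $U\subset H/W$ be the $\theta$-part of $H^1$ of the upper level. It contains $L$, so $\operatorname{rank}U>j$ by Lemma 5.1. If $k=2$, both $a$ and $\operatorname{rank}U$ are even. In all cases, then, $\operatorname{rank}U=a$. This means:

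$(*)$ On a nearby smooth curve, every class in $H$ restricts to zero on the subsurface corresponding to any lower component.

Fix a lower component $v$. By $(*)$, $\omega_v=dF$ for a meromorphic function $F$ on $v$. Let $\mathcal D$ consist of the $\theta$-divisors that are supported on the $\tau$-orbit of $v$ and have degree zero on each component. Their multidegree is zero, so (1) holds. Put $\ell=\dim\mathcal D$.

**Step 2: the component $v$ has fewer than $\ell$ moduli.** The relative periods of $\omega_v$ define a linear form on $\mathcal D$. By equivariance, this linear form determines $F$ on $Z\cap v$ up to an additive constant. All finite critical values of $F$ are attained on $Z\cap v$.

If the linear form were zero, $F$ would be branched over at most one finite value. It would then be a power map of $\mathbb P^1$, and $v$ would have one node and at most one marked point. This contradicts stability.

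So $\ell\ge1$, and the linear form defines a point of $\mathbb P^{\ell-1}$. By Riemann's existence theorem, this point determines $v$, with its marked points and nodes, up to finitely many choices. Let $T_v$ be the image of $T$ in the moduli space of the pointed curve $v$ together with the action of its stabilizer. Then $\dim T_v\le\ell-1$.

**Step 3: the classes come from $T_v$.** For $D\in\mathcal D$, the class $\Psi(D,D')|_T$ is a combination of $\psi$-classes at points of $v$. So it comes from $T_v$.

To treat $\Phi$, take any point of $T$, with dual graph $\Gamma$. Let $\Gamma_v\subset\Gamma$ be the graph of the degeneration of $v$. Up to conjugation, the $\theta$-cycles on $\Gamma$ are given by the periods of classes in $H$ on the vanishing cycles. By $(*)$, they vanish on every edge in or adjacent to $\Gamma_v$. The values of a $\theta$-chain on these edges are therefore determined by its boundary.

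Choose $\theta$-chains $f$ and $f'$ on $\Gamma$ bounding the multidegrees of $D$ and $D'$, with $f$ supported on the translates of $\Gamma_v$. Then $f$ is orthogonal to all cycles, for any $\tau$-invariant edge lengths. The graph of each boundary branch through the point is a contraction of $\Gamma$, and so $f$ induces $f_D$ on it.

Near the point, the divisor $\sum_{\Delta'}\Phi_{\Delta'}(D,D')\,\Delta'$ therefore equals the number of translates of $v$ times
$$\sum_{e\in\Gamma_v}f(e)\,\overline{f'(e)}\ \operatorname{div}(\text{smoothing parameter of }e).$$
The values of $f'$ on the edges leaving $v$ are constant along $T$. Given these constants, $f$ and $f'$ restrict on $\Gamma_v$ to the unique eigenchains of the stabilizer with the prescribed boundaries. So the coefficients depend only on the image point in $T_v$. On $T$, the smoothing parameters are those of the nodes of $v$. Hence this divisor is pulled back from $T_v$. ∎

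**Proposition 6.2.** *For $j$ as in Lemma 6.1, we have $\xi^j\det B=\xi^j\det\Psi$. Moreover, $\xi^j\det\Psi\cdot[\Delta]=0$ for every vertical $\Delta$.*

*Proof.* By (7), it suffices for the first claim to show that $\xi^j\frac d{dt}\det(\Psi-t\Phi)=0$. The derivative is a sum of terms $-[\Delta]\det A_{\Delta,i}$, with $\Delta$ vertical. Here $A_{\Delta,i}$ is the matrix $\Psi-t\Phi$ with its $i$-th row replaced by that of $\Phi_\Delta$.

Fix $\Delta$ and choose $T$ as in the lemma. If $\xi^j|_T=0$, then $\Delta$ contributes nothing.

Otherwise, compute $\sum_i\det A_{\Delta,i}$ in a basis of $R^*$ that begins with a basis of $\mathcal D$. The change of basis multiplies this sum by a nonzero constant. If $i\le\ell$, the $i$-th row vanishes by (1). If $i>\ell$, every term of the determinant contains one entry from each of the first $\ell$ rows. By (2), the product of these $\ell$ entries vanishes on $T$.

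The same argument shows that $\xi^j\det\Psi|_T=0$. ∎

### 6.2. Proof of Theorem D

We have $\zeta=k\xi$. The map from $\mathbb PM$ to $\mathbb P\mathcal Q$ has degree $1/k$, because $\tau$ is an automorphism of $(C,[\omega])$. Theorem A and Proposition 6.2 now give the formula for $\operatorname{Vol}(\mathcal Q)$.

Let $k=2$, so that $a=2g-2+s$ and $q=a/2$. We use the normalization of [AEZ], which is the one used in [CMS] in the proof of the case $r=0$. The Masur–Veech measure is Lebesgue measure in the periods over a basis of the anti-invariant lattice $H_1^-(C,Z;\mathbb Z)$. The volume $\mathrm{vol}_{MV}$ is $2d$ times the measure of the set where $C$ has area at most one.

Suppose $s>0$. The Prym lattice $H_1^-(C;\mathbb Z)$ has type $(1,\dots,1,2,\dots,2)$, with $g$ twos. In the corresponding coordinates, $|\det h|=2^{-a}4^{-g}$. Each $D_j$ is the boundary of a chain $c-\tau c$, where $c$ is a path from a fixed point of $\tau$ to $\hat x_j$. So the Masur–Veech measure is $2^{a+2g}d\mathrm{vol}$.

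Suppose $s=0$. Then there are $g-1$ twos. The chains $c-\tau c$ give the combinations of the $D_j$ with even coefficient sum. No other combination occurs. Indeed, an anti-invariant class projects to zero on $C/\tau$, whereas a chain with boundary $D_j$ projects to a cycle with nontrivial monodromy. This index two contributes a factor $4$, and the measure is again $2^{a+2g}d\mathrm{vol}$.

In both cases,
$$\mathrm{vol}_{MV}=2d\cdot2^{a+2g}\cdot\frac{(\pi\mathrm i)^a2^{r-a}}{d!}\,I(\zeta^{a-1})=\frac{2^{r-s+3}(2\pi\mathrm i)^a}{(d-1)!}\,I(\zeta^{a-1}).$$

The formula for $L^+$ follows from Theorem B and Proposition 6.2, with $E$ the $\tau$-invariant part of $H^1$.

It remains to compute $c_{\rm area}$. Away from the vertical divisors, the quadratic differential gives an isomorphism $\omega_{\log}^2\cong L^2\otimes\mathcal O(\sum(m_i+2)x_i)$ on the family of quotient curves. So, modulo vertical divisors,
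$$\psi_i\equiv-\frac\zeta{m_i+2},\qquad\kappa_1\equiv-\frac\zeta4\sum_i(m_i+2).$$
Insert these in Mumford's relation $12\lambda_1=\kappa_1-\sum\psi_i+\delta$. The vertical divisors contribute nothing, by Proposition 6.2. We obtain
$$L^+=\frac1{24}\sum_i\frac{m_i(m_i+4)}{m_i+2}-\frac16\,\frac{I(\delta\,\zeta^{a-2})}{I(\zeta^{a-1})}.$$
By [EKZ, Theorem 2], $L^+$ equals the same first term plus $\frac{\pi^2}3c_{\rm area}$. This gives the formula for $c_{\rm area}$. ∎

## 7. An irrational sum of Lyapunov exponents

We use double covers of a Veech surface branched over moving points. Siegel–Veech constants of such covers were studied by Eskin, Marklof and Morris [EMaM], whose averaging method we follow.

### 7.1. The double pentagon

The double regular pentagon lies in $\mathcal H(2)$. Its five regular Weierstrass points are the midpoints of the sides, which we label cyclically $1,\dots,5$.

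The direction of side $5$ has two cylinders. They are similar, with ratio $(1+\sqrt5)/2$. Their fractions of the total area, and the Weierstrass points on their middle curves, are
$$a_1=\frac{5-\sqrt5}{10},\quad W_1=\{2,3\};\qquad a_2=\frac{5+\sqrt5}{10},\quad W_2=\{1,4\}.$$

By [Ve], the affine group is a lattice with one cusp. It is generated by a rotation and by the product of one Dehn twist in each of these cylinders. On the labels, the rotation acts as a nontrivial cyclic shift and the twist acts as $(23)(14)$. So the group acts through the dihedral group of order ten. It has two orbits on pairs of labels: the set $\mathcal O_+$ of five adjacent pairs, and the set $\mathcal O_-$ of five nonadjacent pairs.

On surfaces of any fixed area, $c_{\rm area}\pi T^2$ is the mean of the sum of the areas of all cylinders of circumference at most $T$. Let $c_0$ be this constant for the orbit of the double pentagon. Its Lyapunov sum is $4/3$ [Ba], so $\pi^2c_0=10/3$ by (6).

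The cylinders of types 1 and 2 come in similar pairs with a fixed ratio. Scaling all cylinders by a common factor does not change their contribution to $c_{\rm area}$. So each type contributes $c_0/2$.

### 7.2. Proof of Theorem E

Write a surface in this orbit as
$$C_0:\ w^2=\prod_{j=1}^5(x-e_j),$$
with form proportional to $dx/w$. Choose a pair $S\in\mathcal O_\pm$ and a non-Weierstrass point $p\in C_0$. Let $C\to C_0$ be the double cover obtained by adjoining a square root of
$$(x-x(p))\prod_{j\in S}(x-e_j).$$
It is branched exactly at $p$ and at its hyperelliptic conjugate. So the pulled-back form lies in $\mathcal H(2,2,1,1)$.

Let $M_\pm$ be the set of these surfaces. It is $GL_2^+(\mathbb R)$-invariant and locally linear of dimension three. It is connected, because the affine group is transitive on $\mathcal O_\pm$. It is closed, because $C$ leaves every compact subset of the stratum when $C_0$ degenerates or $p$ approaches a Weierstrass point. So $M_\pm$ is an affine invariant submanifold, and hence an orbit closure. Its affine measure is given by Haar measure for $C_0$, the uniform measure for $S$, and area measure for $p$.

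Fix a cylinder of type $i$ in $C_0$, and choose a closed geodesic in it uniformly at random. The image of the geodesic in the $x$-plane is a simple closed curve. It encloses the two points $e_j$ on the middle curve of the cylinder, and no other $e_j$. It encloses $x(p)$ exactly when $p$ lies in the cylinder and is closer to the middle curve than the geodesic is.

After relabelling by the affine group, the geodesic therefore lifts to two closed curves exactly when
$$|S\cap W_i|+[\,x(p)\text{ is enclosed}\,]\quad\text{is even}.$$

Let $P_i$ be the probability that $|S\cap W_i|$ is even. Listing the five pairs gives
$$(P_1,P_2)=(\tfrac35,\tfrac15)\ \text{ for }\mathcal O_+,\qquad(P_1,P_2)=(\tfrac15,\tfrac35)\ \text{ for }\mathcal O_- .$$
The point $p$ lies in the cylinder with probability $a_i$. In that case $x(p)$ is enclosed with probability $\frac12$. So the geodesic lifts to two closed curves with probability
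$$b_i=(1-a_i)P_i+\frac{a_i}2,\qquad\text{and}\qquad b_1+b_2=\frac9{10}\pm\frac{\sqrt5}{25}.$$

Passing to the cover doubles the area swept out by a band of closed geodesics. If the geodesics lift to two closed curves, their length is unchanged, and their contribution to $c_{\rm area}$ is multiplied by $2$. Otherwise their length doubles, and the contribution is multiplied by $2/4$. Hence
$$c_{\rm area}(M_\pm)=\frac{c_0}2\sum_{i=1}^2\Big(2b_i+\frac{1-b_i}2\Big)=c_0\Big(\frac{47}{40}\pm\frac{3\sqrt5}{100}\Big).$$
Thus $\pi^2c_{\rm area}=\frac{47}{12}\pm\frac{\sqrt5}{10}$. Formula (6) gives
$$\Lambda(H^1)=\frac{25}{36}+\frac{47}{36}\pm\frac{\sqrt5}{30}=2\pm\frac{\sqrt5}{30}.\qquad∎$$
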